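\documentclass[twoside,reqno,12pt]{amsart}
\usepackage{amssymb,a4,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\partial}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Fractional Calder\'on problem for systems]{Generic uniqueness in the fractional Calder\'on problem for elliptic systems and in anisotropic elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider positive elliptic systems of second order with general matrix principal symbols on closed manifolds of dimension at least two. Within a residual class of smooth systems, the local source--to--solution map of a fractional power determines the manifold, the bundle, and the operator. We also show that the dynamic Dirichlet--to--Neumann map on an arbitrary boundary patch is injective on a residual set of smooth three-dimensional elastic media. It determines the density and all $21$ stiffness components, without assumptions of analyticity, symmetry, or convexity. The main step is to prove that, for a generic system with several wave speeds, unique continuation takes place at the fastest speed.
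\end{abstract}

\maketitle

\section{Introduction and statement of results}

In an anisotropic inverse problem one seeks the direction dependent leading coefficients of a differential operator from remote measurements. The theory is well developed when these coefficients form a Riemannian metric. The boundary control method \cite{Be,BK}, combined with Tataru's unique continuation theorem \cite{Ta}, recovers the metric from wave or spectral data. Feizmohammadi, Ghosh, Krupchyk, and Uhlmann \cite{FGKU} solved the fractional anisotropic Calder\'on problem by a reduction to this method, and a solution of the smooth anisotropic Calder\'on problem itself has appeared in the preprint \cite{OA1}.

Much less is known when the principal symbol is a general matrix, the central example being anisotropic elasticity. Such a system has several wave speeds. Signals can travel at the largest of them, whereas unique continuation is guaranteed only at the smallest, even for analytic coefficients. The boundary control method needs the two speeds to agree. See \cite{BL} for the resulting difficulties in the isotropic case.

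We show that this obstruction is absent for generic smooth systems, and we use this to prove global uniqueness. Let $M$ be a smooth closed connected manifold of dimension $n\ge2$ with a smooth positive density, and let $E\to M$ be a Hermitian vector bundle of rank $N$. Denote by $\mathcal P(M,E)$ the set of self-adjoint second order differential operators $P$ on $E$ having smooth coefficients, positive spectrum, and principal symbol $A(x,\xi)$ positive definite for $\xi\neq0$. With the $C^\infty$ topology this is an open subset of a separable Fr\'echet space. A subset is \emph{residual} if it contains a countable intersection of open dense sets. For $\alpha\in(0,1)$ and a nonempty open set $\mathcal O\subset M$, the local source--to--solution map is
\[
L_{P,\mathcal O}f=(P^{-\alpha}f)|_{\mathcal O},\qquad f\in C_0^\infty(\mathcal O;E).
\]

\begin{thm}\label{thm_main}
For every $(M,E)$ there is a residual set $\mathcal G(M,E)\subset\mathcal P(M,E)$ such that the following holds. Let $\alpha\in(0,1)$ and $P_j\in\mathcal G(M_j,E_j)$, $j=1,2$. Suppose that $M_1$ and $M_2$ share a nonempty open set $\mathcal O$ over which the densities, the Hermitian bundles, and the operators coincide, and that
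\[
L_{P_1,\mathcal O}=L_{P_2,\mathcal O}.
\]
Then there are a diffeomorphism $\Phi:M_1\to M_2$ and a smooth bundle isomorphism $S:E_1\to E_2$ covering $\Phi$, both equal to the identity over $\mathcal O$, such that
\begin{equation}\label{eq_gauge}
(Uu)(\Phi(x))=S(x)u(x)
\end{equation}
defines a unitary operator $U:L^2(M_1;E_1)\to L^2(M_2;E_2)$ with $UP_1=P_2U$.
\end{thm}

Our second result concerns elastic waves. Let $\Omega\subset\R^3$ be a bounded connected open set with smooth boundary. Let $\mathcal E(\overline\Omega)$ be the space, with the $C^\infty$ topology, of pairs $(\rho,\mathbf C)$ smooth on $\overline\Omega$, where $\rho>0$ and the real tensor $\mathbf C=(C_{ijkl})$ satisfies $C_{ijkl}=C_{jikl}=C_{klij}$ and is positive definite on symmetric matrices. Summing over repeated indices, set
\begin{equation}\label{eq_elastic}
(Pu)_i=-\rho^{-1}\p_j(C_{ijkl}\p_lu_k),\qquad (\mathcal Nu)_i=\mathbf n_jC_{ijkl}\p_lu_k|_{\p\Omega},
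\end{equation}
where $\mathbf n$ is the outer unit normal. Let $\Gamma\subset\p\Omega$ be open and nonempty. For $f\in C_0^\infty((0,\infty)\times\Gamma;\R^3)$, let $u^f$ solve $(\p_t^2+P)u^f=0$ with zero initial data and with $u^f=f$ on $(0,\infty)\times\p\Omega$. The local Dirichlet--to--Neumann map is
\[
\Lambda^\Gamma_{\rho,\mathbf C}f=\mathcal Nu^f|_{(0,\infty)\times\Gamma}.
\]

\begin{thm}\label{thm_elastic}
There is a residual set $\mathcal G(\overline\Omega)\subset\mathcal E(\overline\Omega)$ with the following property. If $(\rho_j,\mathbf C_j)\in\mathcal G(\overline\Omega)$, $j=1,2$, and $\Lambda^\Gamma_{\rho_1,\mathbf C_1}=\Lambda^\Gamma_{\rho_2,\mathbf C_2}$ for some nonempty open $\Gamma\subset\p\Omega$, then $\rho_1=\rho_2$ and $\mathbf C_1=\mathbf C_2$ in $\Omega$.
\end{thm}

\begin{rem}
Theorem \ref{thm_main} is false on all of $\mathcal P(M,E)$. Let $P_0=-\Delta_g+1$, and let $\Psi$ be a volume preserving diffeomorphism which is the identity on $\mathcal O$ and is not an isometry. Then $P_0\oplus P_0$ and $P_0\oplus\Psi^*P_0$ have the same data, and only the first has a scalar principal symbol.
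\end{rem}

The fractional Calder\'on problem originates in \cite{GSU}. Following \cite{Fe,FGKU}, a metric has been recovered on complete manifolds \cite{CO}, from exterior data \cite{FGKRSU}, and together with a potential \cite{FKU}. The systems treated in \cite{KOP,Ch,QU} are of Laplace or Dirac type and have a single wave speed.

For isotropic elasticity, the wave speeds are determined under geometric hypotheses in \cite{Ra,SUV}, and the static problem is the subject of \cite{OA2}. The anisotropic results known to us concern piecewise constant or piecewise analytic media \cite{CNO,HNZ}, transversely isotropic media under a convexity condition \cite{HUV}, the recovery of a generic tensor from its slowness surface \cite{HILV}, gauge freedoms \cite{IS}, and boundary determination \cite{ISSW}.

\begin{rem}
We know of no earlier global uniqueness theorem on a residual set of smooth, fully anisotropic media. Conjugate points, trapped rays, and conical points of the slowness surface are all allowed here. On the other hand, in both theorems each of the two operators must belong to the residual set. We do not decide whether Theorem \ref{thm_elastic} holds for every pair of smooth media.
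\end{rem}

We turn to the ideas behind the proofs. The fastest wave is governed by
\[
F(x,\xi)=\max_{|p|=1}\langle A(x,\xi)p,p\rangle^{1/2}.
\]
This is a norm in $\xi$, being a maximum of Euclidean norms, and it is continuous in $x$. Let $d$ be the length distance on $M$ defined by the dual norm. We call $P$ \emph{sharp} if the following two conditions hold at every interior point $x_0$.
\begin{itemize}
\item[(a)] For some $\xi$, all eigenvalues of $A(x_0,\xi)$ are simple.
\item[(b)] Let $u\in H^1$ solve $(\p_t^2+P)u=0$ near $(t_0,x_0)$ and vanish on one side of a $C^1$ hypersurface through this point. If the conormal $(\tau,\xi)$ there satisfies $|\tau|<F(x_0,\xi)$, then $u=0$ near $(t_0,x_0)$.
\end{itemize}
Condition (b) includes the characteristic hypersurfaces of the slower waves. It therefore fails for every homogeneous medium with more than one speed, as one sees from slow plane waves. Nevertheless, it holds generically.

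\begin{thm}\label{thm_sharp}
The sharp operators form a residual subset of $\mathcal P(M,E)$. The media for which the operator \eqref{eq_elastic} is sharp in $\Omega$ form a residual subset of $\mathcal E(\overline\Omega)$.
\end{thm}

The mechanism is mode conversion. When a slow front meets a small scatterer, it emits a fast wave which runs ahead of the front. We prove that the rest of the solution cannot cancel this wave. Hence a solution vanishing ahead of a slow front must also vanish at the scatterer for a definite additional time, however weak the scatterer is. Many thin layers of scatterers add these gains up to a fixed amount, and Baire's theorem completes the argument. The exclusion of cancellation uses complex geometric optics, in the spirit of H\"ormander's proof of nonsolvability \cite{Ho60}.

For sharp operators, the data determine the operators of multiplication by distance functions. We recover the manifold from the algebra which they generate, an idea taken from the eikonal algebras of Belishev and Demchenko \cite{BD}.

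Section \ref{sec_inverse} derives Theorems \ref{thm_main} and \ref{thm_elastic} from Theorem \ref{thm_sharp}, which is proved in Section \ref{sec_sharp}.

\section{Proof of Theorem \ref{thm_main} and Theorem \ref{thm_elastic}}\label{sec_inverse}

We treat the two settings together at first. In the elastic case $M=\overline\Omega$, the density is $\rho\,dx$, functions take values in $\R^3$, and $P$ has domain $H^2\cap H^1_0$. In this section, an elastic operator is called sharp if it extends to a sharp operator in a neighborhood of $\overline\Omega$.

\subsection{Domains of influence}

\begin{lem}\label{lem_influence}
Let $P$ be sharp, $f\in L^2$, $u(t)=\cos(t\sqrt P)f$, and $a>0$.
\begin{itemize}
\item[(i)] Let $\omega\subset M$ be open and nonempty. Then $u=0$ on $(-a,a)\times\omega$ if and only if $f=0$ on $\{d(\cdot,\omega)<a\}$.
\item[(ii)] Let $\omega\subset\p\Omega$ be open and nonempty. Then $\mathcal N\int\chi(t)u(t)\,dt=0$ on $\omega$ for all $\chi\in C_0^\infty(-a,a)$ if and only if $f=0$ on $\{d(\cdot,\omega)<a\}$.
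\end{itemize}
In particular, an eigenfunction cannot vanish on $\omega$ in case (i), or have zero traction on $\omega$ in case (ii).
\end{lem}

\begin{proof}
Sufficiency is finite speed of propagation, which we obtain by the method of Davies and Gaffney. The form $\mathfrak q$ of $P$ satisfies
\[
\Re\mathfrak q(e^{-\phi}w,e^{\phi}w)=\mathfrak q(w,w)-(A(x,d\phi)w,w)
\]
for real Lipschitz $\phi$. Take $\phi=-(1-\epsilon)\lambda\, d(\cdot,\omega)$ and $w=e^\phi(P+\lambda^2)^{-1}f$, with $\lambda>0$ and $0<\epsilon<1$. This gives $\epsilon\lambda^2\|w\|\le\|e^\phi f\|$. If $f=0$ on $\{d(\cdot,\omega)<a\}$ in case (i), the Laplace transform $\lambda(P+\lambda^2)^{-1}f$ of $u$ is therefore $O(e^{-(1-\epsilon)a\lambda})$ in $L^2(\omega)$ as $\lambda\to\infty$. Hence $u=0$ on $(-a,a)\times\omega$. In case (ii), apply this to small neighborhoods of $\omega$.

For necessity, let $X$ be a connected manifold without boundary on which (b) holds, and let $v$ be a smooth solution on $(-a,a)\times X$. Put
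\[
\theta(x)=\inf\big(\{|t|:(t,x)\in\supp v\}\cup\{a\}\big).
\]
This function is lower semicontinuous. We claim that it is $1$-Lipschitz for the length distance of $X$.

Let $\delta>0$, and suppose that a $C^1$ function $\phi$ touches $\theta_\delta=(\theta^2+\delta)^{1/2}$ from below at $x$. If $\theta(x)=a$, then $d\phi(x)=0$. Otherwise, $(t^2+\delta)^{1/2}-\phi$ has a local minimum on $\supp v$ at one of the points $(\pm\theta(x),x)$. Its $t$ derivative has modulus less than one, so (b) gives $F(x,d\phi)\le1$.

Now work in a small chart. Choose a norm $\|\cdot\|$, smooth away from $0$, slightly larger than the dual norm of $F$ throughout the chart. Let $G$ be smooth, with $G'\ge1$ and $G(s)=s$ for small $s$, and growing so fast that $y\mapsto\theta_\delta(y)+G(\|y-x\|)$ attains its minimum inside the chart. By the preceding paragraph, the minimum can only be at $y=x$. Thus $\theta_\delta(x)\le\theta_\delta(y)+\|y-x\|$ for nearby $x,y$. Summing along curves, shrinking the charts, and letting $\delta\to0$ proves the claim.

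In case (i), apply the claim in the interior of $M$ to time mollifications of $u$, with slightly smaller $a$. In case (ii), such a mollification has zero Cauchy data on $\omega$. Extend it by zero to a thin exterior collar over $\omega$, and apply the claim to the union of $\Omega$, $\omega$, and this collar. The last assertion follows by taking $a$ large.
\end{proof}

\subsection{From a unitary equivalence to a bundle isomorphism}
We identify a scalar function with the operator of multiplication by it.

\begin{prop}\label{prop_unitary}
Let $P_1,P_2$ be sharp, and let $U$ be unitary with $UP_1=P_2U$. Suppose that
\begin{equation}\label{eq_dist}
Ud_1(q,\cdot)U^{-1}=d_2(q,\cdot)
\end{equation}
for all $q$ in a common nonempty open subset of the $M_j$, or of the $\p M_j$. Then $U$ has the form \eqref{eq_gauge}. Here $\Phi:M_1\to M_2$ is a homeomorphism fixing these points $q$ and is a diffeomorphism of the interiors. The map $S$ is smooth in the interior, and each $S(x)$ is a positive multiple of a unitary map.
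\end{prop}

\begin{proof}
Let $\mathcal A$ be the set of $\varphi\in C(M_1;\R)$ such that $U\varphi U^{-1}=\tilde\varphi$ for some $\tilde\varphi\in C(M_2;\R)$. It is a closed unital algebra, and hence a lattice. Let $\varphi\in\mathcal A$, with $\omega=\{\varphi>0\}$ nonempty, and let $\tilde\omega=\{\tilde\varphi>0\}$. Then $U1_\omega U^{-1}=1_{\tilde\omega}$. By Lemma \ref{lem_influence}, $U$ maps $L^2(\{d_1(\cdot,\omega)\ge a\})$ onto $L^2(\{d_2(\cdot,\tilde\omega)\ge a\})$ for every $a>0$. Thus $d_1(\cdot,\omega)\in\mathcal A$.

Let $Z=\{q\in M_1:d_1(q,\cdot)\in\mathcal A\}$, a closed set. If $\mathcal A$ separates $q$ from every other point, then $q\in Z$. Indeed, a convergent sum of squares gives $\varphi\in\mathcal A$ with $\varphi\ge0$ and zero set $\{q\}$, and $d_1(\cdot,\{\varphi<\epsilon\})\to d_1(\cdot,q)$ uniformly as $\epsilon\to0$.

Let $\Sigma$ be a small compact piece of a smooth hypersurface through $x_0$, with conormal $\nu$ at $x_0$ and $F(x_0,\nu)=1$. Suppose that $Z$ contains $\Sigma$ and all points of $M_1$ near $x_0$ on the negative side of $\Sigma$. We claim that $Z$ contains a neighborhood of $x_0$.

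By (a), the eigenvalues of $A(x_0,\xi)$ are simple for a dense set of $\xi$. Choose a basis $\xi^1,\dots,\xi^n$ of such covectors close to $\nu$, with $F(x_0,\xi^l)=1$. Then $F$ is smooth near $(x_0,\xi^l)$, and $\nu\cdot\p_\xi F(x_0,\xi^l)>0$ by Euler's identity. Solve $F(x,d\psi_l)=1$ near $x_0$ with $d\psi_l(x_0)=\xi^l$. The function $\psi_l$ is locally $1$-Lipschitz for $d_1$. It increases at unit rate along its characteristics, which have unit speed and cross $\Sigma$ towards the positive side. Therefore
\[
\psi_l(x)=\min_{q\in\Sigma}\big(\psi_l(q)+d_1(q,x)\big)
\]
on the positive side near $x_0$, once $\Sigma$ is small enough. The right hand side belongs to $\mathcal A$. As the $\psi_l$ are coordinates, $\mathcal A$ separates the points on that side near $x_0$ from each other. It also separates them from the points of $Z$ and, by means of $d_1(x_0,\cdot)$, from distant points. The claim follows.

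By \eqref{eq_dist}, and by the claim applied to a piece of $\p M_1$ in the boundary case, $Z$ has nonempty interior. If $Z\ne M_1$, some coordinate ball in the interior of $Z$ touches the boundary of this interior at a point of $M_1\setminus\p M_1$. This contradicts the claim. Thus $Z=M_1$, and $\mathcal A=C(M_1;\R)$ by the Stone--Weierstrass theorem. The same argument applies to $U^{-1}$. Hence $\tilde\varphi=\varphi\circ\Phi^{-1}$ for a homeomorphism $\Phi$, which fixes the points in \eqref{eq_dist} and preserves the interiors.

The operators $U^{\pm1}$ preserve the domains of all powers of $P_j$, and they transport supports by $\Phi^{\pm1}$. They therefore preserve smooth sections with compact support in the interior. The identity $U(\varphi U^{-1}w)=(\varphi\circ\Phi^{-1})w$ shows that $\Phi^{-1}$ is smooth in the interior, and the same holds for $\Phi$. Being an isomorphism of modules of sections, $U$ is given by a smooth bundle isomorphism $S$. Finally, $(\tilde\varphi Uu,Uu)=(\varphi u,u)$ for all $\varphi$ gives the statement about $S(x)$.
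\end{proof}

\subsection{Proof of Theorem \ref{thm_main}}
Let $\mathcal G(M,E)$ be the set of sharp operators. We begin with the moment argument of \cite{FGKU}, in the form given in \cite{FKU}. For $f,h\in C_0^\infty(\mathcal O;E)$, put
\[
k(t)=(e^{-tP_1}f,h)-(e^{-tP_2}f,h).
\]
For small $|s|$, the waves $\cos(s\sqrt{P_j})f$ are supported in $\mathcal O$, and so they coincide. The formula
\[
e^{-tP}=(4\pi t)^{-1/2}\int_\R e^{-s^2/4t}\cos(s\sqrt P)\,ds
\]
gives $k(t)=O(e^{-c/t})$ as $t\to0$. Moreover, $k$ decays exponentially at infinity. Replacing $f$ by $P_1^mf=P_2^mf$ gives the same bounds for $k^{(m)}$, and the equality of the data gives $\int_0^\infty k^{(m)}(t)t^{\alpha-1}dt=0$. Integrating by parts and setting $s=1/t$, we find
\[
\int_0^\infty k(1/s)s^{-\alpha-1}s^m\,ds=0,\qquad m=0,1,\dots.
\]
An integrable, exponentially decaying function with vanishing moments is zero. Thus $k=0$.

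It follows that $U:e^{-tP_1}f\mapsto e^{-tP_2}f$, for $t\ge0$ and $f\in C_0^\infty(\mathcal O;E)$, preserves inner products. These vectors span dense subspaces. Indeed, the eigenprojections of a vector orthogonal to them vanish on $\mathcal O$, and so are zero by Lemma \ref{lem_influence}. Hence $U$ extends to a unitary operator with $UP_1=P_2U$, equal to the identity on $L^2(\mathcal O;E)$. Lemma \ref{lem_influence} (i), applied to shrinking neighborhoods of $q\in\mathcal O$, gives \eqref{eq_dist}. Proposition \ref{prop_unitary} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm_elastic}}
An algebraic lemma will remove the gauge; compare \cite{IS}. To a constant positive stiffness tensor associate
\[
W(p,\xi)=C_{ijkl}p_i\xi_jp_k\xi_l=\langle A(\xi)p,p\rangle.
\]
The symmetries of $\mathbf C$ give $W(p,\xi)=W(\xi,p)$.

\begin{lem}\label{lem_algebra}
The following statements hold for an open dense cone of positive stiffness tensors on $\R^3$.
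\begin{itemize}
\item[(i)] If $G\in GL_3(\R)$ and $W(p,G\xi)=W(Gp,\xi)$ for all $p,\xi$, then $G$ is scalar.
\item[(ii)] If $f\in\R^3$ and $(C_{ijkl}-C_{ilkj})f_j=0$ for all $i,k,l$, then $f=0$.
\end{itemize}
\end{lem}

\begin{proof}
Regard $W$ as a symmetric bilinear form on $S^2\R^3$, evaluated at $p\otimes p$ and $\xi\otimes\xi$. The map $\mathbf C\mapsto W$ is an isomorphism of $21$-dimensional spaces. Indeed, a quadratic form vanishing on all symmetrized products of two vectors is divisible by the determinant, and hence is zero.

In (i) we may assume that $\det G=1$. Then $A(G\xi)=G^tA(\xi)G$, so $G$ preserves the positive homogeneous polynomial $\det A(\xi)$. Its integer powers are therefore bounded, and $G$ is conjugate to a rotation by some angle $\theta$. These matrices form a semialgebraic set of dimension at most $7$, since they lie in $SL_3$ and have eigenvalue $1$.

The induced map on $S^2\R^3$ is symmetric with respect to $W$. It is semisimple, with eigenvalues $1,1,e^{\pm i\theta},e^{\pm2i\theta}$, and distinct complex eigenspaces are $W$-orthogonal. If $G\ne I$, all multiplicities are at most $4$, so $W$ lies in a space of dimension at most $10+3$. Thus (i) fails only on a semialgebraic set of dimension at most $20$.

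Statement (ii) holds for isotropic tensors with distinct Lam\'e parameters. It therefore holds outside a proper algebraic set.
\end{proof}

Fix an open ball $\Omega_0\supset\overline\Omega$. Restriction $\mathcal E(\overline{\Omega_0})\to\mathcal E(\overline\Omega)$ is a continuous open surjection of Polish spaces, so it takes residual sets to residual sets. By Theorem \ref{thm_sharp}, the media having a sharp extension to $\Omega_0$ are residual. Let $\mathcal G(\overline\Omega)$ consist of those which also satisfy the conclusions of Lemma \ref{lem_algebra} at every rational point of $\Omega$. This set is residual.

Take two media in $\mathcal G(\overline\Omega)$ with the same data. By the Laplace transform and analytic continuation, the Dirichlet--to--Neumann maps $\Lambda_j(z)$ of $P_j-z$ agree on $\Gamma$. For either medium, let $\phi_k$ be an orthonormal eigenbasis with eigenvalues $z_k$. Green's formula gives
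\[
\frac{d}{dz}\langle\Lambda(z)f,h\rangle=-\sum_k\frac{\langle f,\mathcal N\phi_k\rangle\langle h,\mathcal N\phi_k\rangle}{(z_k-z)^2},\qquad f,h\in C_0^\infty(\Gamma;\R^3).
\]
The poles determine $TT^*$ for every eigenvalue, where $T$ is the map $\phi\mapsto\mathcal N\phi|_\Gamma$ on the eigenspace. Each $T$ is injective by Lemma \ref{lem_influence}. Consequently there is an orthogonal $U$ with $UP_1=P_2U$ and
\begin{equation}\label{eq_traction}
\mathcal N_2Uu=\mathcal N_1u\quad\text{on }\Gamma.
\end{equation}
This holds first for eigenfunctions, and then for all $u$ in the domain of $P_1$. Lemma \ref{lem_influence} (ii) gives \eqref{eq_dist} for $q\in\Gamma$. By Proposition \ref{prop_unitary}, $U$ has the form \eqref{eq_gauge}, where $S(x)$ is a positive multiple of an orthogonal matrix $R(x)$.

Let $W_1$ and $W_2$ be the forms of $\mathbf C_1/\rho_1$ at $x$ and of $\mathbf C_2/\rho_2$ at $\Phi(x)$. Comparing principal symbols, we get
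\[
W_2(Rp,R\xi)=W_1(p,G\xi),\qquad G=D\Phi^tR.
\]
The left hand side is symmetric in $p$ and $\xi$. By Lemma \ref{lem_algebra} (i), $G$ is scalar at rational points, and hence everywhere. Thus $\Phi$ is conformal, and by Liouville's theorem it is a M\"obius transformation. It fixes $\Gamma$ pointwise and preserves $\Omega$, so $D\Phi=I$ on $\Gamma$. The differential of a nonaffine M\"obius transformation takes each value at most twice. Hence $\Phi$ is the identity, $R=\pm I$, and
\[
\mathbf C_1/\rho_1=\mathbf C_2/\rho_2=:\tilde{\mathbf C},\qquad Uu=su,\qquad s=\pm(\rho_1/\rho_2)^{1/2}.
\]
The two operators $\rho^{1/2}P\rho^{-1/2}$ therefore coincide. Each has the form
\[
w\mapsto-(\p_j+f_j)\tilde C_{ijkl}(\p_l-f_l)w_k,\qquad f=\tfrac12\nabla\log\rho.
\]
Comparing first order terms and using Lemma \ref{lem_algebra} (ii), we find that $\rho_1/\rho_2$ is constant. Then $\mathcal N_2Uu=s^{-1}\mathcal N_1u$, and \eqref{eq_traction} gives $s=1$. \qed

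\section{Proof of Theorem \ref{thm_sharp}}\label{sec_sharp}

\subsection{Preliminary reductions}
Let $\mathcal X$ be either $\mathcal P(M,E)$ or $\mathcal E(\overline\Omega)$. We first show that (a), required at all points, is an open dense condition. Openness follows from compactness.

The constant symbols violating (a) form an algebraic set of codimension greater than $n$. For general systems, the values of $A$ at $n(n+1)/2>n$ suitable covectors can be prescribed independently, and each must have zero discriminant. In elasticity, $A(dx_1)$ and $A(dx_2)$ have only the entry $C_{1212}/\rho$ in common, so their trace free parts are independent. A multiple eigenvalue of a real symmetric matrix is a condition of codimension two, and the total codimension is at least four. Thus, in a chart, almost every constant perturbation of the leading coefficients achieves (a) at all points. Treating finitely many charts in turn proves density.

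In local coordinates and an orthonormal frame, the wave operator can be written as
\[
L=\rho(x)\p_t^2+Q(x,\p_x),
\]
where $Q$ is formally self-adjoint for Lebesgue measure. In the case of $\mathcal P(M,E)$ we choose coordinates in which $\rho$ is constant. In both classes, the operators with polynomial coefficients on a fixed small coordinate ball are dense.

We introduce a finite dimensional real vector space $\mathcal B$ of scalar valued operators with constant coefficients. For $\mathcal P(M,E)$ it consists of the operators $Bu=\sum b_ku_k$, $b\in\C^N$. For elasticity it consists of $Bu=\sum b_{kl}\p_lu_k$ with $(b_{kl})$ real and symmetric. Write $\bar B$ for the operator with conjugate coefficients. The following properties are preserved by linear changes of $x$.
\begin{itemize}
\item[(B1)] If $w\in C_0^\infty$ is real and small, then $L+B^*wB$ belongs to $\mathcal X$. In elasticity this replaces $C_{ijkl}$ by $C_{ijkl}+wb_{ij}b_{kl}$.
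\item[(B2)] If $Bu=0$ in an open set for all $B\in\mathcal B$, then $Qu=0$ there.
\item[(B3)] If $\zeta\in\C^n$ and $\mathbf r\in\C^N$ are nonzero, then $\bar B(\zeta)\mathbf r\ne0$ for all $B$ outside a proper subspace of $\mathcal B$.
\end{itemize}
We shall also use Holmgren's theorem for systems, see \cite[Section 8.6]{Ho}. It states that if a distribution solves a square system with analytic coefficients and vanishes on one side of a noncharacteristic $C^1$ hypersurface, then it vanishes near that hypersurface.

\subsection{Complex geometric optics}
Until the end of Section \ref{subsec_layer}, we fix a constant coefficient operator $L_0=\rho_0(\p_t^2-A_0(\p_x))$ which satisfies (a) and
\begin{equation}\label{eq_slow}
F_0(dx_1)>1.
\end{equation}
Thus the plane $t+x_1=0$ moves more slowly than the fastest wave. Write $x=(x_1,x')$ and $p(\lambda,\zeta)=\det(\lambda^2-A_0(\zeta))$.

\begin{lem}\label{lem_root}
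There are $\xi'\in\R^{n-1}\setminus\{0\}$ and $\lambda_0$ with $\Re\lambda_0>0$ such that the equation $p(\lambda,-\mu,i\xi')=0$ has a simple root $\mu(\lambda)$, holomorphic near $\lambda_0$, for which the real part of
\[
g(\lambda)=\lambda-\mu(\lambda)
\]
takes both signs in every neighborhood of $\lambda_0$.
\end{lem}

\begin{proof}
The polynomial $p$ is monic in $\lambda$, so by (a) it has no repeated factor. The coefficient of $\zeta_1^{2N}$ is a nonzero constant, and hence the discriminant in $\zeta_1$ is a nonzero polynomial in $(\lambda,\zeta')$. Choose $\xi'\neq0$ so that at $\zeta'=i\xi'$ it has only finitely many zeros in $\lambda$.

For real $\xi\ne0$ the eigenvalues of $A_0(i\xi)$ are negative. Thus no root $\mu$ is purely imaginary when $\Re\lambda>0$ or $\lambda=0$. For large positive $\lambda$, some root has $\mu/\lambda$ close to $1/F_0(dx_1)$, so that $0<\Re\mu<\lambda$. Continue this root to a small positive $\lambda$ along a path in the right half plane which avoids the zeros of the discriminant. Its real part stays positive. At the end of the path it exceeds $\lambda$, because the real parts of the roots are bounded away from zero near $\lambda=0$. Hence $g$ is nonconstant and $\Re g(\lambda_0)=0$ at some point of the path. The open mapping theorem completes the proof.
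\end{proof}

We say that $L$ is \emph{$\delta$-close} to $L_0$ if its coefficients extend holomorphically to the unit ball of $\C^n$ and their distance from those of $L_0$, in the supremum norm, is less than $\delta$. Let $Q^t$ be the transpose of $Q$ for the bilinear pairing $\int u\cdot v\,dx$.

The next lemma is the analytic WKB construction, see \cite[Chapter 9]{Sj}. We include a proof because it is essential that the exponent $c_0$ be independent of $L$ and $\chi$.

\begin{lem}\label{lem_wkb}
There are a disc $D\Subset\{\Re\lambda>0\}$ centered at $\lambda_0$ and constants $\delta_0,r_0,c_0,C_0>0$, depending only on $L_0$, with the following property. Let $L$ be $\delta$-close to $L_0$, with $\delta\le\delta_0$. On $\{x\in\C^n:|x|<r_0\}\times D$ there are holomorphic functions $\varphi$, $y'$, $\mathbf r$, with values in $\C$, $\C^{n-1}$, $\C^N\setminus\{0\}$, such that $d_x\varphi\ne0$, $y'|_{x_1=0}=x'$, and
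\begin{equation}\label{eq_phase}
|\varphi+\mu(\lambda)x_1-i\xi'\cdot x'+x'\cdot x'|\le C_0|x_1|(|x|+\delta).
\end{equation}
For every polynomial $\chi$ on $\C^{n-1}$ and all large $\kappa$, there is $v$, holomorphic in $(x,\lambda)$, with
\begin{equation}\label{eq_wkb}
v=e^{\kappa\varphi}\big(\chi(y')\mathbf r+O(\kappa^{-1})\big),\qquad
(Q^t+\kappa^2\lambda^2\rho)v=e^{\kappa\varphi}O(e^{-c_0\kappa}).
\end{equation}
The implied constants may depend on $\chi$.
\end{lem}

\begin{proof}
Let $q(x,\zeta)=\rho(x)(\lambda^2-A(x,\zeta)^t)$. For small $D$ and $\delta_0$, and $\zeta'$ near $i\xi'$, the equation $\det q=0$ has a simple root
\[
\zeta_1=-\mu(\lambda)+O(\delta+|\zeta'-i\xi'|).
\]
Solve the corresponding eikonal equation with $\varphi|_{x_1=0}=i\xi'\cdot x'-x'\cdot x'$. This gives \eqref{eq_phase}. Write
\[
e^{-\kappa\varphi}(Q^t+\kappa^2\lambda^2\rho)e^{\kappa\varphi}=\kappa^2K_0+\kappa K_1+K_2,
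\]
where $K_j$ has order $j$ and $K_0=q(x,d\varphi)$.

As the root is simple, $K_0$ has corank one, and its left and right null vectors satisfy $\mathbf l\cdot(\p_{\zeta_1}q)\mathbf r\neq0$. Normalize $\mathbf l$ so that this product is $1$. The operator $\alpha\mapsto\mathbf l\cdot K_1(\alpha\mathbf r)$ is then a vector field transversal to $x_1=0$, plus a function. Multiply $\mathbf r$, and divide $\mathbf l$, by an integrating factor, and straighten the vector field. We obtain
\[
\mathbf l\cdot K_1(\alpha\mathbf r)=\p_{y_1}\alpha
\]
in holomorphic coordinates $y=(x_1,y')$ with $y'|_{x_1=0}=x'$. A nonvanishing minor of $K_0$ provides a holomorphic matrix $T$ such that $K_0Tw=w$ whenever $\mathbf l\cdot w=0$. These steps use only the implicit function theorem and ordinary differential equations. All domains and bounds are therefore uniform in $L$ and $\lambda$.

Set $a_{-1}=0$ and $a_0=\chi(y')\mathbf r$. For $k\ge1$, define
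\begin{align*}
a_k'&=-T(K_1a_{k-1}+K_2a_{k-2}),\\
a_k&=a_k'-\mathbf r\int_0^{y_1}\mathbf l\cdot(K_1a_k'+K_2a_{k-1})\,dy_1.
\end{align*}
By induction, $\mathbf l\cdot(K_1a_k+K_2a_{k-1})=0$ and $K_0a_k+K_1a_{k-1}+K_2a_{k-2}=0$.

Write $\ll$ for majorization of Taylor coefficients in $y$. Let $w=y_1+\dots+y_n$ and $\Theta_k=k!(R-w)^{-k-1}$. For a small uniform $R\le1$, all coefficients in the recursion are $\ll C(2R-w)^{-1}$. Moreover,
\begin{gather*}
\p_{y_j}\Theta_k=\Theta_{k+1},\qquad \Theta_k\ll\Theta_{k+1},\\
\int_0^{y_1}\Theta_{k+1}\,dy_1\ll\Theta_k,\qquad (2R-w)^{-1}\Theta_k\ll R^{-1}\Theta_k.
\end{gather*}
It follows inductively that $a_k\ll C_\chi C^k\Theta_k$, with a new uniform $C$. On a smaller ball, $a_k$ and its first two derivatives are thus bounded by $C'_\chi (C')^kk!$, with $C'$ uniform. The function $v=e^{\kappa\varphi}\sum_{k\le\kappa/(eC')}\kappa^{-k}a_k$ satisfies \eqref{eq_wkb}.
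\end{proof}

\subsection{One layer of scatterers}\label{subsec_layer}
Let $m\ge2n+6$ be an integer. Choose $\beta$ of the form $e^{-x\cdot x}$ times a real polynomial, such that
\[
\int\beta\,dx=1,\qquad\int x^\gamma\beta\,dx=0\quad\text{for }1\le|\gamma|\le m.
\]
A \emph{configuration} is a finite list of pairs $(x^i,B_i)\in\R^n\times\mathcal B$. It defines the operators
\begin{equation}\label{eq_Lh}
L_h=L+h^{m+1}\sum_iB_i^*\,\beta\Big(\frac{x-x^i}h\Big)B_i,\qquad h>0.
\end{equation}
The functions $h^{m+1}\beta((x-x^i)/h)$ are entire, and they tend to zero in $C^m(\R^n)$ as $h\to0$.

\begin{lem}\label{lem_layer}
There are $\delta,c\in(0,1/2)$, depending only on $L_0$, with the following property. Let $L$ be $\delta$-close to $L_0$. Among the configurations of any given length with all $|x_1^i|<c$, there is an open dense set for which the following holds for every $m\geq 2n+6$.

Let $u_h\to u$ weakly in $H^1(\{|t|<2,\ |x|<1\})$ along a sequence $h\to0$. Suppose that $L_hu_h=0$, and that $u_h=0$ for $t+x_1<0$. Then for every $\phi\in C_0^\infty(0,1)$,
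\[
B_i(\phi*_tu)(t,x^i)=0\quad\text{if }t<2c\text{ and }|x^i|<c.
\]
Here $u$ is extended by zero to $t\le-2$.
\end{lem}

\begin{proof}
Replace $u_h$ and $u$ by their convolutions with $\phi$. This preserves the equation and the support condition. All time derivatives are now bounded in $H^1$, and elliptic regularity bounds them in $H^m_{\rm loc}$. With $k=\lfloor m/2\rfloor$, the $u_h$ are therefore bounded in $C^{k+1}_{\rm loc}$ and converge in $C^1_{\rm loc}$.

Below, $C$ and the implied constants may depend on everything except $h$, $\kappa$, and $\lambda$. The constants $\vartheta,r,\ell,C_1,c_1,c_2$ depend only on $L_0$. We choose $c$ small in terms of them.

\emph{Step 1: constants.} Let $\frac12D$ be the concentric disc of half the radius. By Lemma \ref{lem_root} and the two constants theorem, there is $\vartheta>0$ such that, for holomorphic $J$, for $R>0$, and for either sign,
\begin{equation}\label{eq_two}
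|J|\le\min(1,e^{\pm R\Re g})\text{ on }D\quad\Longrightarrow\quad|J|\le e^{-2\vartheta R}\text{ on }\tfrac12D.
\end{equation}
By \eqref{eq_phase}, we can fix $\delta$, $r$, and $C_1$ so that for real $|x|\le2r$ we have $|\varphi|\le C_1|x|$ and
\begin{equation}\label{eq_weight}
\Psi:=x_1\Re\lambda+\Re\varphi\le x_1\Re g+\vartheta|x_1|-|x'|^2\le C_1|x_1|-|x'|^2.
\end{equation}
Let $\Pi=\{|x_1|<\ell,\ |x'|<r\}$. Take $\ell\le r$ so small that $C_1\ell<\frac12\min(r^2,c_0)$ and $\Re\varphi<\frac14\Re\lambda$ on $\overline\Pi\times D$. We require $2c<\ell$ and $2C_1c\le\vartheta\ell$.

The open dense set of configurations is defined by three conditions:
\begin{itemize}
\item no $x^i$ lies on $\p\Pi$;
\item the points $y'(x^i,\lambda_0)$, for $x^i\in\Pi$, are distinct;
\item $\bar B_i(d\varphi)\mathbf r\ne0$ at $(x^i,\lambda_0)$ for $x^i\in\Pi$.
\end{itemize}
Density follows from (B3) and from the fact that $y'(\cdot,\lambda_0)$ is real analytic and nonconstant on $\Pi$.

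\emph{Step 2: exclusion of cancellation.} Fix a smooth $\chi_0(t)$ equal to $1$ for $t\le1/2$ and to $0$ for $t\ge1$. Write $\hat w=\int e^{-\kappa\lambda t}\chi_0w\,dt$, and put $f_h=Lu_h=(L-L_h)u_h$. By the support condition, $\hat u_h$ and its derivatives of order at most $k+1$ are $O(e^{\kappa x_1\Re\lambda})$. Also,
\[
(Q+\kappa^2\lambda^2\rho)\hat u_h=\hat f_h+O(e^{-\kappa\Re\lambda/2}).
\]
Let $v$ be as in Lemma \ref{lem_wkb}. Green's formula gives
\[
I(\lambda):=\int_\Pi\hat f_h\cdot v\,dx=J_+(\lambda)+J_-(\lambda)+J_0(\lambda).
\]
Here $J_\pm$ are the boundary integrals over $x_1=\pm\ell$. The term $J_0$ contains the integral over $|x'|=r$ and the errors in the two equations. All terms are holomorphic in $D$. By \eqref{eq_wkb}, \eqref{eq_weight}, and the choice of $\ell$, the term $J_0$ decays exponentially in $\kappa$, at a rate depending only on $L_0$, and
\begin{equation}\label{eq_J}
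|J_\pm|\le C\kappa\, e^{\kappa\ell(\pm\Re g+\vartheta)}.
\end{equation}

We shall take $\kappa$ to be a constant multiple of $\log(1/h)$. The function $f_h$ is bounded, and it is $O(h^\infty)$ for $|x_1|>2c$. Hence $|I|\le Ce^{2C_1c\kappa}\le Ce^{\vartheta\ell\kappa}$. At each point of $D$, \eqref{eq_J} bounds one of $J_\pm$ by $C\kappa e^{\vartheta\ell\kappa}$. The identity $J_++J_-=I-J_0$ then bounds the other in the same way. We can therefore apply \eqref{eq_two}, with $R=\kappa\ell$, to $J_\pm/(C\kappa e^{\vartheta\ell\kappa})$. This gives $|J_\pm|\le C\kappa e^{-\vartheta\ell\kappa}$ on $\frac12D$. Thus, for some $c_1>0$,
\begin{equation}\label{eq_I}
|I|\le Ce^{-c_1\kappa}\quad\text{on }\tfrac12D.
\end{equation}

\emph{Step 3: separation of the scatterers.} Define $\kappa$ by $h^{m+n+1}=e^{-c_1\kappa/2}$. Since $3k\ge m+n+1$, we have $h^k\le e^{-c_1\kappa/6}$. Insert \eqref{eq_Lh} into $I$ and move $B_i^*$ onto $v$. The boundary terms, and the tails of the Gaussians outside small neighborhoods of the $x^i$, contribute $O(h^\infty)$. Taylor's formula and the vanishing moments of $\beta$ give
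\[
-h^{-m-n-1}I=\sum_{x^i\in\Pi}B_i\hat u_h(x^i)\,\bar B_iv(x^i)+O(h^k\kappa^{k+1}e^{2C_1c\kappa}).
\]
Require $C_1c\le c_1/48$. By \eqref{eq_I}, the sum is $O(e^{-c_1\kappa/12})$. Using \eqref{eq_wkb}, we obtain on $\frac12D$
\begin{equation}\label{eq_system}
\sum_{x^i\in\Pi}\big(e^{\kappa\varphi}B_i\hat u_h\big)(x^i)\Big[\big(\chi(y')\bar B_i(d\varphi)\mathbf r\big)(x^i)+O(\kappa^{-1})\Big]=O(e^{-c_1\kappa/12}).
\end{equation}
Let $\chi$ run through Lagrange interpolation polynomials for the points $y'(x^i,\lambda_0)$. Then \eqref{eq_system} is a square linear system. As $\kappa\to\infty$, its matrix converges to a holomorphic matrix which is diagonal and invertible at $\lambda_0$. Choose a circle about $\lambda_0$, in $\frac12D\setminus\frac14D$, on which the limit is invertible, and solve the system there. For $|x^i|<c$ we have $|e^{-\kappa\varphi(x^i)}|\le e^{C_1c\kappa}$. By the maximum principle,
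\begin{equation}\label{eq_small}
|B_i\hat u_h(x^i)|\le Ce^{-c_1\kappa/24},\qquad\lambda\in\tfrac14D,\quad|x^i|<c.
\end{equation}

\emph{Step 4: return to the time variable.} For such $i$, the functions
\[
Y_h(z)=\int e^{-z(t+c)}\chi_0(t)B_iu_h(t,x^i)\,dt
\]
are uniformly bounded in $\Re z\ge0$. The harmonic measure of $\frac14D$ relative to the right half plane is at least a constant times $\Re\lambda$ for $\lambda$ near $0$, by Hopf's lemma. Apply the two constants theorem to $\lambda\mapsto Y_h(\kappa\lambda)$, using \eqref{eq_small}. We get
\[
|Y_h(z)|\le Ce^{-c_2\Re z}
\]
when $\Re z\geq0$ and $|z|/\kappa$ is small. Here $c_2>0$, and $C$ is independent of $z$. As $h\to0$, the limit satisfies this bound in the whole half plane. By the Paley--Wiener theorem, $\chi_0(t)B_iu(t,x^i)=0$ for $t+c<c_2$. It remains to require $3c\le c_2$ and $c\le1/4$.
\end{proof}

\subsection{Many layers and the category argument}
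We write $z=(t,x)$.

\begin{prop}\label{prop_meagre}
Let $L^0\in\mathcal X$ satisfy (a), let $x^0$ be an interior point, and let $\nu=(\tau,\xi)$ satisfy $|\tau|<F^0(x^0,\xi)$. There are a neighborhood $\mathcal V$ of $L^0$, a coordinate ball $V$ about $x^0$, and $\gamma\in(0,1)$ with the following property.

Let $Z_r\subset\R\times V$ be any ball, with radius $r$ and center $z^*$, and let $Z_{\gamma r}$ be the concentric ball of radius $\gamma r$. For all $L\in\mathcal V$ outside a meagre set, every solution $u\in H^1(Z_r)$ of $Lu=0$ which vanishes for $\nu\cdot(z-z^*)<0$ also vanishes in $Z_{\gamma r}$.
\end{prop}

\begin{proof}
Translate so that $z^*=0$. Given $\epsilon>0$, call a solution \emph{exceptional} if it vanishes for $\nu\cdot z<0$ and
\[
\|u\|_{H^1(Z_r)}\le1,\qquad\|u\|_{L^2(Z_{\gamma r})}\ge\epsilon.
\]
By Rellich's theorem, weak limits of exceptional solutions are exceptional. The operators in $\mathcal V$ having an exceptional solution therefore form a relatively closed set. Suppose that it contains a nonempty open set $\mathcal W$. It suffices to reach a contradiction, with $\mathcal V,V,\gamma$ chosen independently of $Z_r$, $\epsilon$, and $\mathcal W$.

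If $\tau=0$, we may assume that $\nu=dx_1$. For small $\theta$, $\mathcal V$, and $V$, all covectors within $\theta$ of $\nu$ are noncharacteristic. Take $L\in\mathcal W$ analytic in $V$, with an exceptional solution $u$. If $x_1+\theta|z|^2/(2r)$ took a value below $\theta r/8$ on $\supp u$, its minimum there would be attained in $Z_{r/2}$. This contradicts Holmgren's theorem. Hence $u=0$ in $Z_{\gamma r}$ for $\gamma=\theta/16$, which is impossible.

\emph{Geometry of the layers.} Now let $\tau\ne0$. After reversing time if necessary, normalizing $\nu$, and changing $x$ linearly, we have $\nu\cdot z=s:=t+x_1$. Let $L_0$ be the principal part of $L^0$ frozen at $x^0$. It satisfies \eqref{eq_slow}. Take $\delta$ and $c$ from Lemma \ref{lem_layer}.

Choose $\eta\in(0,c/20)$ so that $dt+(1+\eta)dx_1$ is noncharacteristic for $L_0$. Then choose $\theta\in(0,\eta)$, $\mathcal V$, and $V$ so that two things hold for every $L\in\mathcal V$ at every point of $V$. All covectors within $\theta$ of $dt+(1+\eta)dx_1$ are noncharacteristic, and the leading coefficients are within $\delta/2$ of those of $L_0$.

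Let $a=a_0r$, let $K$ be a large integer, and put $\sigma=a/(6K)$. For $0\le k\le K$, define
\begin{gather*}
p_k=-a+3k\sigma,\qquad\psi(x)=\theta|x'|^2/(2r),\\
G_k(x)=kc\sigma/2-\eta(x_1-p_k)-\psi(x),\qquad R_k=\{z\in Z_r:x_1>p_k,\ s<G_k\}.
\end{gather*}
On the set $\{x_1\ge p_k,\ 0\le s\le G_k\}$ we have $s\le a$, $|x_1|\le a+a/\eta$, and $|x'|^2\le2ra/\theta$. Fix $a_0$, depending only on $\eta$ and $\theta$, so that all these sets lie in $Z_{r/2}$. We have $p_K=-a/2$ and $G_K(0)\ge ca/12-ca/40>0$. Thus $R_K\supset Z_{\gamma r}$ for some $\gamma>0$ independent of $r$ and $K$. This fixes $\gamma$.

Call $L\in\mathcal W$ \emph{$k$-admissible} if the following conditions hold. First, its coefficients in $V$ are restrictions of entire functions. Second, for every real $x^*$ with $|x^*|\le r/2$ and $x^*_1\in\{p_1,\dots,p_k\}$, the operator $\sigma^2L$ is $\delta$-close to $L_0$ in the variables $(t/\sigma,(x-x^*)/\sigma)$. An operator in $\mathcal W$ with polynomial coefficients in $V$ is $K$-admissible when $K$ is large. Fix such a $K$, with $\sigma<r/10$. We prove the following statement by induction on $k$:
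\begin{equation}\label{eq_induction}
\text{every $k$-admissible $L$ has an exceptional solution vanishing in $R_k$.}
\end{equation}
For $k=K$ this is the desired contradiction. For $k=0$ it holds because $R_0\subset\{s<0\}$.

\emph{Adding a layer.} Assume \eqref{eq_induction} for $k$, and let $L$ be $(k+1)$-admissible. Consider the compact set
\[
Y=\{x_1=p_{k+1},\ 0\le s\le G_{k+1}\}.
\]
Cover its spatial projection by finitely many balls $|x-x^*|<c\sigma$ with centers in that projection. For each center, put
\[
s^*=kc\sigma/2-5\eta\sigma-\psi(x^*),\qquad t^*=s^*-p_{k+1}.
\]
The cell $\{|t-t^*|<2\sigma,\ |x-x^*|<\sigma\}$ lies in $Z_r\cap\{x_1>p_k\}$, and $G_k\ge s^*$ in it. So its part where $s<s^*$ lies in $R_k$.

Choose a configuration in the slab $|x_1-p_{k+1}|<c\sigma$ which, after rescaling, belongs to the open dense set of Lemma \ref{lem_layer} for each of these cells. Rescaling \eqref{eq_Lh} only multiplies $h$ and the $B_i$ by positive constants, and the conditions defining this set are unaffected by such factors. Choose $m$ so large that $\mathcal W$ contains a $C^m$ neighborhood of $L$. Form $L_h$ by \eqref{eq_Lh}, multiplying the Gaussians by a fixed cutoff equal to one on $V$. By (B1), $L_h\in\mathcal W$ for small $h$.

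For small $h$ the operator $L_h$ is also $k$-admissible. Indeed, on a complex ball of radius $\sigma$ whose real center lies on one of the planes $x_1=p_1,\dots,p_k$, we have
\[
\Re\big((x-x^i)\cdot(x-x^i)\big)\ge(2-c)^2\sigma^2-\sigma^2>0.
\]
The perturbation therefore tends to zero uniformly on these balls.

By the induction hypothesis, $L_h$ has an exceptional solution $u_h$ vanishing in $R_k$. A weak limit $u$ is an exceptional solution for $L$ vanishing in $R_k$. By Lemma \ref{lem_layer}, for $\phi\in C_0^\infty(0,\sigma)$ we have, in each cell,
\[
B_i(\phi*_tu)(t,x^i)=0\quad\text{if }t<t^*+2c\sigma\text{ and }|x^i-x^*|<c\sigma.
\]

Repeat this for a sequence of configurations which become dense in the product of the slab and $\mathcal B$, and pass to a weak limit once more. For fixed $\phi$, the mollified solutions of the fixed equation $Lu=0$ converge in $C^1_{\rm loc}$. The new limit $u$ is exceptional and vanishes in $R_k$. In each cell it satisfies $Bu=0$, for all $B\in\mathcal B$, where $|x-x^*|<c\sigma$ and $t<t^*+2c\sigma$. By (B2), $\p_t^2u=0$ there. Since $u=0$ for $s<s^*$ over this ball, we conclude that
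\[
u=0\quad\text{for }|x-x^*|<c\sigma,\ s<s^*+c\sigma.
\]
At the points of $Y$ over this ball,
\[
s\le G_{k+1}\le s^*+c\sigma/2+6\eta\sigma<s^*+c\sigma.
\]
Hence $u=0$ near $Y$.

Suppose that $u\ne0$ in $R_{k+1}$. Then $s-G_{k+1}$ attains a negative minimum on $\supp u\cap\{x_1\ge p_{k+1}\}$, at a point of $Z_{r/2}$. This point is not in $Y$, so $x_1>p_{k+1}$ there. The conormal $dt+(1+\eta)dx_1+d\psi$ is noncharacteristic, and $L$ is analytic in $V$. This contradicts Holmgren's theorem and completes the induction.
\end{proof}

We can now finish the proof of Theorem \ref{thm_sharp}. Fix $(L^0,x^0,\nu)$ as in Proposition \ref{prop_meagre}, and normalize $|\nu|=1$ in the coordinates used there. Remove from $\mathcal V$ the meagre sets belonging to all balls with rational center and radius.

Let $L$ be one of the remaining operators. Suppose that a solution vanishes on the negative side of a $C^1$ hypersurface through $z_0\in\R\times V$, whose unit conormal $\nu'$ at $z_0$ satisfies $|\nu'-\nu|<\gamma/10$. Take a small rational $r$ and a rational $z^*$ within $\gamma r/10$ of $z_0-\frac12\gamma r\nu$. On the half ball $Z_r\cap\{\nu\cdot(z-z^*)<0\}$ we have $\nu'\cdot(z-z_0)\le-\gamma r/5$. For small $r$ the solution therefore vanishes on this half ball. It then vanishes on $Z_{\gamma r}$, which contains $z_0$.

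Thus every triple $(L^0,x^0,\nu)$ has a neighborhood in which (b) holds, apart from a meagre set of operators. The space of these triples is second countable, so countably many such neighborhoods cover it. Since (a) holds on an open dense set, Theorem \ref{thm_sharp} follows. \qed

\end{document}
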